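\documentclass[12pt]{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\providecommand{\keywords}[1]{\textbf{Keywords.} #1}
\providecommand{\MSC}[1]{\textbf{AMS Subject Classifications.} #1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Herm}{\mathbb{H}}
\newcommand{\ens}[1]{\left\{#1\right\}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\clos}[1]{\overline{#1}}
\newcommand{\loc}{\mathrm{loc}}
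\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Trace}{\mathrm{Trace}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\Env}{\mathrm{Env}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\coneb}{\mathcal{C}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Pz}{\mathcal{P}_0}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Om}{\Omega}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Symmetrization and optimal uniform estimates for complex degenerate elliptic equations comparable to the Monge-Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove a comparison theorem of Talenti type for strong supersolutions of complex equations whose operator dominates the Monge-Amp\`ere operator. After symmetrization, such a supersolution lies above an explicit radial function. No symmetry is assumed. This gives the complex Alexandrov-Bakelman-Pucci estimate of Abja, Dinew and Olive with its best constant, under the weakest possible condition on the rearrangement of the right-hand side, and in the class $W^{2,n}_{\loc}$, whose exponent cannot be lowered. The main step is a P\'olya-Szeg\H{o} type inequality for the Monge-Amp\`ere energy. It also shows that centered balls minimize the relative capacity among compact subsets of the unit ball of given volume.
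\end{abstract}

\keywords{complex Monge-Amp\`ere operator, maximum principle, symmetrization, best constants}

\vspace{0.2cm}
\MSC{35J70, 35B45, 32W20, 32U20}

\section{Introduction}

The Alexandrov-Bakelman-Pucci estimate controls a supersolution of an elliptic equation by an integral norm of the right-hand side, however rough the coefficients are. On a bounded domain $\Om\subset\CC^n$ it requires the $L^{2n}$ norm. This is too much if the equation involves only the complex Hessian $D^2u=(u_{i\bar j})_{1\le i,j\le n}$, that is, for problems of the form
\begin{equation}\label{problem}
\begin{cases}
G(z,D^2u)\le g & \text{a.e. in }\Om,\\
u\ge0 & \text{on }\partial\Om.
\end{cases}
\end{equation}
Starting from Ko\l odziej's theorem \cite{Kol98} on the Monge-Amp\`ere equation, Abja, Dinew and Olive obtained the following result. We write $\Herm^n$ for the space of Hermitian $n\times n$ matrices and $\coneb_n$ for the cone of positive definite ones.

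\begin{theorem}[\cite{ADO20}]\label{thm ADO}
Let $G(z,A)$ be measurable. Suppose that, for a.e. $z\in\Om$, the function $G(z,\cdot)$ is $C^1$, concave and positively homogeneous of degree $1$ on an open convex cone $\Gamma(z)\supset\coneb_n$, and that $G(z,\cdot)\ge\det^{1/n}$ on $\coneb_n$. Let $r>n$, $p>n$ and $g\in L^p(\Om)$. If $u\in W^{2,r}_{\loc}(\Om)\cap C^0(\clos\Om)$ satisfies $D^2u\in\Gamma(z)$ a.e. and \eqref{problem}, then, with $g_+=\max(g,0)$,
$$\sup_\Om\,(-u)\le C(n,\mathrm{diam}\,\Om,r,p)\norm{g_+}_{L^p(\Om)}.$$
\end{theorem}

For smoother functions the condition on $f=g_+^n$ has since been weakened. Using the method of Guo, Phong and Tong \cite{GPT23}, Liu \cite{Liu24} bounded $C^2$ supersolutions in terms of $\int f\,\Theta(\log f)$, for any positive increasing $\Theta$ with $\int^\infty\Theta^{-1/n}<\infty$. In the scale
\begin{equation}\label{scale}
f\in L(\log L)^n(\log\log L)^\gamma
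\end{equation}
this means $\gamma>n$. On compact manifolds, Qiao \cite{Qia24} proved uniform estimates for $\gamma>n$ and showed that they may fail for $\gamma\le n-1$, and Mc Gowan \cite{McG26} treated operators which are neither concave nor homogeneous. These works do not identify the best constant, and they leave aside the range $n-1<\gamma\le n$.

For the Laplace operator, questions of this kind are all answered by Talenti's theorem \cite{Tal76}, which compares the symmetrization of a solution with the radial solution of the symmetrized problem. There are versions for real Hessian equations \cite{Tal81,Tso89}. The complex case is harder, because symmetrization does not preserve plurisubharmonicity. Berman and Berndtsson \cite{BB14} proved that it does for $S^1$-invariant functions in the ball, and that it then decreases the Monge-Amp\`ere energy. Without invariance, sharp Moser-Trudinger inequalities were recently obtained by Deng, Wang, Wang and Zhou \cite{DWWZ26} and by Chen and Ma \cite{CM26}, through the classification of the solutions of a mean field equation.

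The purpose of this paper is to prove the analogue of Talenti's theorem for \eqref{problem}, with no invariance assumption.

\subsection{Assumption on the operator and notation}

Throughout, $\Om\subset\CC^n$ is a domain contained in some ball of radius $R$. We denote by $\norm z$ the Euclidean norm, by $B_R$ the open ball of radius $R$ centered at $0$, by $\abs A$ the Lebesgue measure of a set $A$, and we put $\omega_n=\abs{B_1}=\pi^n/n!$.

For each $z\in\Om$ we are given a set $\Gamma(z)$ with $\coneb_n\subset\Gamma(z)\subset\Herm^n$ and a function $G(z,\cdot):\Gamma(z)\to\R$. We keep only one of the hypotheses of Theorem \ref{thm ADO}: for a.e. $z\in\Om$,
\begin{equation}\label{comparison}
G(z,P)\ge(\det P)^{\frac1n},\quad\forall P\in\coneb_n.
\end{equation}
It holds for the normalized $m$-Hessian operators $\left(\sigma_m/\binom nm\right)^{1/m}$, and for the linear operators $\frac1n\Trace(a(z)A)$ with $a(z)\in\coneb_n$ and $\det a(z)\ge1$. Many more examples are given in \cite{ADO20,HL23}.

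The decreasing rearrangement of a measurable function $f\ge0$, extended by zero outside its domain, is
$$f^*(a)=\inf\ens{s\ge0\ \middle|\ \abs{\ens{f>s}}\le a},\quad a\ge0.$$
We shall use the classical identity
\begin{equation}\label{HL}
\int_0^bf^*=\sup_{\abs A\le b}\int_Af\,dV.
\end{equation}
For integrable $f\ge0$ we set
\begin{equation}\label{def W}
\W_R[f](a)=\frac1n\int_a^{\abs{B_R}}\left(\frac1{\omega_n}\int_0^bf^*\right)^{\frac1n}\frac{db}b,\quad0\le a\le\abs{B_R}.
\end{equation}
This is finite for $a>0$ and may be infinite for $a=0$. The function $-\W_R[f](\omega_n\norm z^{2n})$ is the radial solution of the Monge-Amp\`ere equation in $B_R$ with zero boundary values and density $f^*(\omega_n\norm z^{2n})$, see Example \ref{ex radial}.

\subsection{Main result and comments}

We write $u_-=\max(-u,0)$.

\begin{theorem}\label{main thm}
Assume \eqref{comparison} and let $g_+\in L^n(\Om)$. If $u\in W^{2,n}_{\loc}(\Om)\cap C^0(\clos\Om)$ satisfies $D^2u\in\Gamma(z)$ a.e. and \eqref{problem}, then
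\begin{equation}\label{talenti}
(u_-)^*(a)\le\W_R[g_+^n](a),\quad\forall a\in[0,\abs{B_R}].
\end{equation}
In particular,
\begin{equation}\label{sup estim}
\sup_\Om\,(-u)\le\frac{(n!)^{\frac1n}}{n\pi}\int_0^{\abs{B_R}}\left(\int_0^b(g_+^n)^*\right)^{\frac1n}\frac{db}b.
\end{equation}
\end{theorem}

We show in Section \ref{sect ex} that the statement is optimal in three respects. Both inequalities are equalities for the Monge-Amp\`ere equation in $B_R$ with bounded, radially nonincreasing data. If the integral in \eqref{sup estim} diverges, there is no uniform bound in terms of the rearrangement of $g_+$. Finally, the theorem is false in $W^{2,r}$ for every $1\le r<n$, even for linear operators and constant $g$.

In terms of the usual norms, Theorem \ref{main thm} reads as follows.

\begin{corollary}\label{main cor}
Under the assumptions of Theorem \ref{main thm}, let $f=g_+^n$ and suppose $f\not\equiv0$.
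\begin{enumerate}[(i)]
\item\label{cor Lp}
For $n<p<\infty$,
$$\sup_\Om\,(-u)\le C_{n,p}\,R^2\left(\frac1{\abs{B_R}}\int_\Om g_+^p\,dV\right)^{\frac1p},$$
where $C_{n,p}$ is the supremum of $\frac1n\int_0^1(\int_0^b\varphi^n)^{1/n}\frac{db}b$ over all nonincreasing $\varphi\ge0$ with $\norm\varphi_{L^p(0,1)}=1$. This constant is the best possible, and
$$e^{-\frac np}\frac p{p-n}\le C_{n,p}\le\frac p{p-n}.$$
\item\label{cor Orlicz}
If $n\ge2$ and $\Theta\in C^1([0,\infty))$ satisfies $\Theta\ge0$, $\Theta'>0$ and $I=\int_0^\infty(\Theta')^{-\frac1{n-1}}<\infty$, then
$$\sup_\Om\,(-u)\le2R^2+R^2I^{\frac{n-1}n}\left(\frac1{\abs{B_R}}\int_\Om f\,\Theta(\log_+f)\,dV\right)^{\frac1n}.$$
\item\label{cor Ln}
For every $s>0$,
$$\abs{\ens{u<-s}}\le\abs{B_R}\exp\left(-\frac{n\,\omega_n^{1/n}\,s}{\norm{g_+}_{L^n(\Om)}}\right).$$
\end{enumerate}
\end{corollary}

\begin{remark}
The weight $\Theta(t)=(e+t)^n\log^\gamma(e+t)$ is admissible in \ref{cor Orlicz} for all $\gamma>n-1$. Together with Example \ref{ex radial}, this shows that on domains the uniform estimate holds in the scale \eqref{scale} exactly when $\gamma>n-1$.
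\end{remark}

\begin{remark}
For the Monge-Amp\`ere equation in the ball, the comparison also holds for continuous pluripotential solutions (Theorem \ref{thm psh}). It therefore gives the best constant in Ko\l odziej's estimate there. We also prove that
$$\abs K\le\abs{B_1}\exp\left(-n\,\capa(K)^{-\frac1n}\right)$$
for compact $K\subset B_1$, with equality for centered balls (Corollary \ref{cor cap}). This inequality was known with an additional factor, polynomial in $\capa(K)^{-1/n}$ in \cite{ACKPZ09} and equal to $\exp(1+\frac12+\dots+\frac1n)$ in \cite[Theorem 1.3]{DWWZ26}.
\end{remark}

\begin{remark}
The proof shows that $g_+^n$ can be replaced by the restriction of $\det D^2u$ to the set $\ens{u<0,\ D^2u\in\coneb_n}$. This set already appears in \cite{Liu24}, so that for $C^2$ functions the removal of concavity and homogeneity is not new in itself.
\end{remark}

The proof has two steps. The first is an inequality of P\'olya-Szeg\H{o} type for the Monge-Amp\`ere energy. We compare the energy with Gram determinants of polynomials, and we symmetrize these determinants one variable at a time, using P\'olya's bound for the area of a lemniscate. The link between energy and Gram determinants is due to Berman and Boucksom \cite{BBo10}. The use of monic polynomials for a monomial order goes back to Zaharjuta \cite{Zah75} and Witt Nystr\"om \cite{WN14}, and a similar reduction to monomials is used for ideals in \cite{dFEM04}. The second step turns the energy inequality into a pointwise comparison, by means of a differential inequality along a family of envelopes. These are rooftop envelopes in the sense of \cite{DR16}. Other envelopes were used for uniform estimates by Guedj and Lu \cite{GL21}.

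After the examples of Section \ref{sect ex}, the two steps are carried out in Sections \ref{sect energy} and \ref{sect psh}. Section \ref{sect proof} contains the passage to Sobolev supersolutions and the proof of Corollary \ref{main cor}.

\subsection{Some examples showing optimality}\label{sect ex}

We begin with the case of equality.

\begin{example}\label{ex radial}
Let $\Om=B_R$, $\Gamma(z)=\coneb_n$ and $G=\det^{1/n}$. Let $g$ be a positive, bounded, nonincreasing function of $\norm z$, and let $f=g^n$. Put $t=\norm z^2$ and
$$u(z)=\chi(t)=-\W_R[f](\omega_nt^n),\quad\text{so that}\quad(t\chi'(t))^n=\frac1{\omega_n}\int_0^{\omega_nt^n}f^*.$$
The eigenvalues of $D^2u$ are $\chi'$, with multiplicity $n-1$, and $(t\chi')'$. Hence, almost everywhere,
$$\det D^2u=\frac{((t\chi')^n)'}{nt^{n-1}}=f^*(\omega_nt^n)=f(z).$$
Since $f^*(\omega_nt^n)\le(\chi')^n\le\sup f$, we have $0<(t\chi')'\le\chi'\le\sup g$. Thus $u\in W^{2,\infty}(B_R)$ and $D^2u\in\coneb_n$ a.e. The function $u$ solves \eqref{problem}, and equality holds in \eqref{talenti} for every $a$.

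If $g$ is unbounded, the functions $u_k$ associated with $\min(g,k)$ all solve \eqref{problem}, and $\sup(-u_k)$ increases to $\W_R[f](0)$, whether this number is finite or not. For instance, let $n\ge2$, $L_1=\log\frac1b$, $L_2=\log L_1$, $L_3=\log L_2$, and $f^*(b)=b^{-1}L_1^{-n-1}(L_2L_3)^{-n}$ for small $b$. Then \eqref{scale} holds with $\gamma=n-1$. But $\int_0^bf^*\sim\frac1n(L_1L_2L_3)^{-n}$ as $b\to0$, so $\W_R[f](0)=\infty$, in agreement with \cite{Qia24}.
\end{example}

The next example concerns the Sobolev exponent. It follows the coated spheres construction of \cite{HS62}. See \cite{LM16} for a related phenomenon for the real Hessian.

\begin{example}\label{ex Sobolev}
Let $n\ge2$. We construct $u\in C^0(\clos{B_1})$, belonging to $W^{2,r}(B_1)$ for all $1\le r<n$, such that
\begin{equation}\label{bad u}
u=0\text{ on }\partial B_1,\qquad u(0)\le-1,\qquad D^2u\ge0\text{ and }\det D^2u=0\text{ a.e.}
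\end{equation}
The building block is the nonpositive $C^{1,1}$ function
$$\varphi(z)=
\begin{cases}
3\norm z^2-\log4 & \text{if }\norm z\le\frac12,\\
1+\log\norm z^2-\norm z^2 & \text{if }\frac12\le\norm z\le1,\\
0 & \text{if }\norm z\ge1.
\end{cases}$$
The matrix $\Id+D^2\varphi$ equals $4\,\Id$ in $B_{1/2}$, and it is nonnegative and singular in the shell $\frac12<\norm z<1$.

Let $u_0=\norm z^2-1$ and $O_0=B_1$. Suppose that $D^2u_j=4^j\Id$ a.e. in an open set $O_j$. By Vitali's theorem, $O_j$ is covered up to a null set by disjoint open balls contained in it, with centers $c_i$ and radii $r_i\le4^{-j}$. Set
$$u_{j+1}(z)=u_j(z)+4^j\sum_ir_i^2\,\varphi\left(\frac{z-c_i}{r_i}\right),$$
and let $O_{j+1}$ be the union of the balls with centers $c_i$ and radii $r_i/2$. Then $D^2u_{j+1}=4^{j+1}\Id$ a.e. in $O_{j+1}$, and $D^2u_{j+1}$ is nonnegative and singular a.e. in $O_j\setminus O_{j+1}$. Moreover $\abs{O_j}=4^{-nj}\omega_n$.

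The difference $u_{j+1}-u_j$ is continuous, nonpositive, zero outside $O_j$ and bounded by $C4^{-j}$. Its real second derivatives are bounded a.e. by $C4^j\one_{O_j}$, so their $L^r$ norms are at most $C4^{j(1-n/r)}$. Hence $u_j$ converges uniformly, and in $W^{2,r}(B_1)$ for $r<n$. The limit $u$ has $D^2u=D^2u_{j+1}$ a.e. outside $O_{j+1}$, and so it satisfies \eqref{bad u}.

Now let $\epsilon>0$. For a.e. $z$ there is a unique $\delta(z)>0$, depending measurably on $z$, such that $M(z)=D^2u(z)+\delta(z)\Id$ has determinant $\epsilon^n$. Take $\Gamma(z)=\Herm^n$ and
$$G(z,A)=\frac\epsilon n\Trace\left(M(z)^{-1}A\right).$$
This operator satisfies \eqref{comparison} by the arithmetic-geometric mean inequality. Being linear, it meets all the requirements of Theorem \ref{thm ADO}. However, $G(z,D^2u)\le\epsilon$ while $\sup(-u)\ge1$.
\end{example}

In contrast with Talenti's theorem, $B_R$ cannot be replaced by the ball having the same volume as $\Om$, even at the cost of a constant.

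\begin{example}
For $L>0$ and $z\in(\CC\setminus\ens0)\times\CC$, let $u=\frac12(\log\abs{z_1}^2)^2+\abs{z_1z_2}^2-L^2$. Then $\Om=\ens{u<0}$ is a bounded domain. The local coordinates $(\zeta_1,\zeta_2)=(\log z_1,z_1z_2)$ have Jacobian $1$, and $u=2(\mathrm{Re}\,\zeta_1)^2+\abs{\zeta_2}^2-L^2$. Hence $\det D^2u=1$ and $\abs\Om$ is a constant multiple of $L^3$. A ball of volume $\abs\Om$ would give a bound of order $L^{3/2}$ in \eqref{sup estim}, whereas $\sup(-u)=L^2$.
\end{example}

\section{Symmetrization and the Monge-Amp\`ere energy}\label{sect energy}

From here on, $B=B_1$. For a continuous plurisubharmonic function $v$, we denote by $\MA(v)$ its Monge-Amp\`ere measure in the sense of Bedford and Taylor, normalized so that
$$\MA(v)=\frac1{\omega_n}\det(D^2v)\,dV\quad\text{when }v\in C^2.$$
We work with the following class and energy:
\begin{gather*}
\Pz=\ens{v\in\PSH(B)\cap C^0(\clos B)\ \middle|\ v=0\text{ on }\partial B,\ \MA(v)(B)<\infty},\\
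\En(v)=\int_B(-v)\,\MA(v).
\end{gather*}
The size of a Borel set $A\subset B$ will be measured by
$$\kappa(A)=\frac1n\log\frac{\omega_n}{\abs A}\in[0,\infty].$$
Thus $A$ has the same volume as the ball $\{\log\norm z^2<-\kappa(A)\}$. For $v\in C^0(\clos B)$ with $v\le0$, we define
\begin{equation}\label{def psi}
\psi_v(\lambda)=\sup_{\tau\ge0}\Big(\tau-\lambda\,\kappa(\ens{v\le-\tau})\Big),\quad\lambda>0,
\end{equation}
where sublevel sets are taken in $B$. The function $\psi_v$ is nonincreasing and $0\le\psi_v\le\sup(-v)$. This section is devoted to the following inequality.

\begin{theorem}\label{thm energy}
For every $v\in\Pz$,
$$\int_0^\infty\psi_v(\lambda)\,n\lambda^{n-1}d\lambda\le\frac{\En(v)}{n+1}.$$
\end{theorem}

To interpret the statement, note that $\psi_v$ is the Legendre transform, in the variable $\log\norm z^2$, of the Schwarz symmetrization of $v$. The theorem says that the largest radial plurisubharmonic minorant of this symmetrization has no more energy than $v$. We shall not need this reformulation. For $S^1$-invariant $v$ it is the result of \cite{BB14}.

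\subsection{Background on pluripotential theory}

The following standard facts will be used here and in the next two sections. Textbook accounts are \cite{Kli91,GZ17}.

\begin{enumerate}[(P1)]
\item\label{P cont}
If continuous plurisubharmonic functions $v_j$ converge locally uniformly to $v$, then $\MA(v_j)\to\MA(v)$ weakly \cite{BT76}.
\item\label{P mass}
Let $v,w\in\PSH(B)\cap C^0(B)$. If $v=w$ outside a compact subset of $B$, then $\MA(v)(B)=\MA(w)(B)$. If $v\le w$, then $\one_{\ens{v=w}}\MA(v)\le\MA(w)$. The latter is a case of Demailly's inequality $\MA(\max(v,w))\ge\one_{\ens{v\ge w}}\MA(v)+\one_{\ens{v<w}}\MA(w)$, see \cite[Chapter 3]{GZ17}.
\item\label{P env}
For $\varphi\in C^0(\clos B)$, the envelope $\Env(\varphi)=\sup\ens{v\in\PSH(B)\mid v\le\varphi}$ is plurisubharmonic and extends continuously to $\clos B$ with boundary values $\varphi$. Its Monge-Amp\`ere measure vanishes on $\ens{\Env(\varphi)<\varphi}$ \cite{Wal68,BT82}.
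\item\label{P holder}
For $v,w\in\Pz$ we have $\int_B(-v)\,\MA(w)\le\En(v)^{\frac1{n+1}}\En(w)^{\frac n{n+1}}$ \cite{Per99}.
\item\label{P CKNS}
If $f\in C^\infty(\clos B)$ is positive, there is a strictly plurisubharmonic $\rho\in C^\infty(\clos B)$ with $\det D^2\rho=f$ in $B$ and $\rho=0$ on $\partial B$ \cite{CKNS85}.
\end{enumerate}

\subsection{Reduction to Gram determinants}

For $\xi\in[0,\infty)^n$ we write $\abs\xi=\xi_1+\dots+\xi_n$. Given an integer $N$ and $w\in C^0(\clos B)$, let
$$L_N(w)=\log\det\left(\int_Bz^\alpha\bar z^\beta e^{-w}dV\right)_{\abs\alpha,\abs\beta\le N}-\log\det\left(\int_Bz^\alpha\bar z^\beta dV\right)_{\abs\alpha,\abs\beta\le N}.$$
We shall estimate this quantity from both sides. In the two statements below, $\Lambda\ge1$ is a fixed integer and $k$ runs over the positive integers.

\begin{proposition}\label{prop lower}
If $w\in C^0(\clos B)$ and $w\le0$, then
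$$\liminf_{k\to\infty}\frac{n!}{k^{n+1}}L_{k\Lambda}(kw)\ge\int_0^\Lambda\psi_w(\lambda)\,n\lambda^{n-1}d\lambda.$$
\end{proposition}

\begin{proposition}\label{prop upper}
Let $w\in C^0(\clos B)$ with $w\le0$ in $B$ and $w=0$ on $\partial B$. Suppose that, on the open set $\ens{w<0}$, $w$ is $C^2$ and $D^2w$ is nonnegative and bounded. Then
$$\limsup_{k\to\infty}\frac{n!}{k^{n+1}}L_{k\Lambda}(kw)\le\frac1{n+1}\int_{\ens{w<0}}(-w)\,\MA(w).$$
\end{proposition}

We first deduce the theorem from these two propositions.

\begin{proof}[Proof of Theorem \ref{thm energy}]
Fix $\eta>0$ and choose $r<1$ such that $v>-\eta$ on $\clos B\setminus B_r$. For small $\delta$, the standard mollifications $v_\delta$ are smooth and plurisubharmonic near $\clos{B_r}$, and $v\le v_\delta\le v+\eta$ on $\clos{B_r}$. Let $w=\min(v_\delta+\eta,0)$ on $\clos{B_r}$ and $w=0$ elsewhere. Since $v_\delta+\eta>0$ on $\partial B_r$, both propositions apply to $w$.

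For $\tau\ge0$ we have $\ens{v\le-\tau-2\eta}\subset\ens{w\le-\tau}$. Together with $\psi_w\ge0$, this gives $\psi_w\ge\psi_v-2\eta$. We also have $-w\le(-v-\eta)_+$. Therefore
$$\int_0^\Lambda(\psi_v(\lambda)-2\eta)\,n\lambda^{n-1}d\lambda\le\frac1{n+1}\int_{B_r}(-v-\eta)_+\,\MA(v_\delta).$$
The function $(-v-\eta)_+$ is continuous with compact support in $B_r$. By \ref{P cont}, the right-hand side has a limit as $\delta\to0$, which is at most $\En(v)/(n+1)$. We conclude by letting $\eta\to0$ and then $\Lambda\to\infty$.
\end{proof}

Here is a first application, which is not needed for the main theorem. The relative capacity of a compact set $K\subset B$ is, in our normalization,
$$\capa(K)=\sup\ens{\MA(v)(K)\mid v\in\PSH(B),\ -1\le v\le0}.$$

\begin{corollary}\label{cor cap}
Every compact set $K\subset B$ satisfies $\capa(K)\ge\kappa(K)^{-n}$. Equality holds for closed balls centered at $0$.
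\end{corollary}

\begin{proof}
We may assume $\abs K>0$. For small $\epsilon$, let $K_\epsilon\subset B$ be the closed $\epsilon$-neighborhood of $K$ and let $v$ be its relative extremal function. It is classical that $v\in\Pz$, $v=-1$ on $K_\epsilon$, $\En(v)=\capa(K_\epsilon)$, and $\capa(K_\epsilon)\to\capa(K)$ as $\epsilon\to0$, see \cite{BT82} and \cite[Chapter 4]{Kli91}. Taking $\tau=1$ in \eqref{def psi}, we get $\psi_v(\lambda)\ge(1-\lambda\kappa(K))_+$. Theorem \ref{thm energy} then gives $\En(v)\ge\kappa(K)^{-n}$. For a centered ball, the extremal function is $\max(\kappa(K)^{-1}\log\norm z^2,-1)$, and its mass is $\kappa(K)^{-n}$.
\end{proof}

\subsection{The lower bound}

We rely on two classical results.

\begin{theorem}[P\'olya \cite{Pol28}, see also {\cite[Sections 5.2 and 5.3]{Ran95}}]\label{thm Polya}
If $q$ is a monic polynomial of degree $d\ge1$ in one complex variable and $r>0$, then the area of $\{\abs q\le r^d\}$ is at most $\pi r^2$.
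\end{theorem}

\begin{theorem}[Pr\'ekopa \cite{Pre71}]\label{thm Prekopa}
If a measure $\mu$ on $\R^n$ has a log-concave density, then $\mu((1-\epsilon)X+\epsilon Y)\ge\mu(X)^{1-\epsilon}\mu(Y)^\epsilon$ for all nonempty convex sets $X,Y$ and all $0<\epsilon<1$.
\end{theorem}

For distinct multi-indices we write $\beta\prec\alpha$ if $\beta_j<\alpha_j$ for the largest $j$ such that $\beta_j\ne\alpha_j$. This is a total order. A polynomial is called \emph{$\alpha$-monic} if it has the form $z^\alpha+\sum_{\beta\prec\alpha}c_\beta z^\beta$.

\begin{lemma}\label{lem sym}
For every Borel set $K\subset B$ there is a Borel set $K^\sharp\subset B$ with $\abs{K^\sharp}=\abs K$ such that, for every $\alpha$ and every $\alpha$-monic polynomial $P$,
$$\int_K\abs P^2dV\ge\int_{K^\sharp}\abs{z^\alpha}^2dV.$$
\end{lemma}

\begin{proof}
We start in one variable. Let $E\subset\CC$ be a bounded Borel set, let $D$ be the centered disc of the same area, and let $q(\zeta)=c\zeta^d+\text{terms of degree less than }d$. We claim that
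\begin{equation}\label{one var}
\int_E\abs q^2\ge\int_D\abs{c\zeta^d}^2.
\end{equation}
This is obvious if $c=0$ or $d=0$. Otherwise we may take $c=1$. Theorem \ref{thm Polya} gives, for all $r>0$,
$$\abs{E\cap\{\abs q>r^d\}}\ge\left(\abs E-\pi r^2\right)_+=\abs{D\cap\{\abs\zeta^d>r^d\}},$$
and \eqref{one var} follows by integration with respect to $d(r^{2d})$.

For a Borel set $A\subset B$, let $m_j(z)$ be the area of the slice of $A$ by the complex line through $z$ parallel to the $j$-th axis. This is a Borel function which does not depend on $z_j$. Put
$$S_jA=\{z\in\CC^n\mid\pi\abs{z_j}^2<m_j(z)\}.$$
Then $S_jA$ is a Borel set, $S_jA\subset S_jB=B$, and $\abs{S_jA}=\abs A$ by Fubini's theorem. We define $K^\sharp=S_1S_2\cdots S_nK$.

Let $P$ be $\alpha$-monic. For $0\le j\le n$, let $P_j$ be the sum of the terms of $P$ whose exponent $\beta$ satisfies $\beta_i=\alpha_i$ for all $i>j$. Thus $P_n=P$ and $P_0=z^\alpha$. By the definition of $\prec$, the degree of $P_j$ in $z_j$ is at most $\alpha_j$, and its part of degree $\alpha_j$ in $z_j$ is $P_{j-1}$. Applying \eqref{one var} on each slice, we find
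$$\int_A\abs{P_j}^2dV\ge\int_{S_jA}\abs{P_{j-1}}^2dV$$
for every Borel set $A\subset B$. It remains to use this successively for $j=n,\dots,1$.
\end{proof}

We now have to compare the integrals of monomials over $K^\sharp$ and over $B$. For a Borel set $A\subset B$ with $\abs A>0$, let
$$h_A(\xi)=\esssup_{z\in A}\sum_{j=1}^n\xi_j\log\abs{z_j}^2,\quad\xi\in(0,\infty)^n.$$
This function is convex and homogeneous of degree $1$. It satisfies $-C\abs\xi\le h_A(\xi)\le0$, because all the $\abs{z_j}$ are bounded away from zero on some subset of $A$ of positive measure. In particular it is continuous. For the ball, the concavity of the logarithm gives
$$h_B(\xi)=\sum_{j=1}^n\xi_j\log\frac{\xi_j}{\abs\xi},$$
and we extend $h_B$ by continuity to $[0,\infty)^n$.

Let $d\theta$ be the Lebesgue measure on the simplex $\Delta=\ens{\theta\in(0,\infty)^n\mid\abs\theta=1}$, normalized to have mass $1$. In the coordinates $\xi=\lambda\theta$, with $\lambda>0$ and $\theta\in\Delta$, we have
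\begin{equation}\label{polar}
n!\,d\xi=n\lambda^{n-1}d\lambda\,d\theta.
\end{equation}

\begin{lemma}\label{lem toric}
For every Borel set $A\subset B$ with $\abs A>0$,
$$\int_\Delta(h_A-h_B)\,d\theta\ge-\kappa(A).$$
\end{lemma}

\begin{proof}
The image of the Lebesgue measure under $z\mapsto(\log\abs{z_1}^2,\dots,\log\abs{z_n}^2)$ is $\mu=\pi^ne^{x_1+\dots+x_n}dx$, which has a log-concave density. Consider the closed convex set
$$X_A=\ens{x\in\R^n\mid\theta\cdot x\le h_A(\theta),\ \forall\theta\in\Delta}.$$
Since $h_A$ is continuous, countably many $\theta$ suffice to define $X_A$. Hence almost every point of $A$ is mapped into $X_A$, and $\mu(X_A)\ge\abs A$. In the same way $\mu(X_B)\ge\omega_n$. By Theorem \ref{thm Prekopa}, the set $X_\epsilon=(1-\epsilon)X_B+\epsilon X_A$ satisfies
$$\mu(X_\epsilon)\ge\omega_n^{1-\epsilon}\abs A^\epsilon=\omega_ne^{-n\epsilon\kappa(A)}.$$

To bound $\mu(X_\epsilon)$ from above, write $(e^{x_1},\dots,e^{x_n})=\lambda\theta$ with $\lambda>0$ and $\theta\in\Delta$. By \eqref{polar}, $d\mu=\omega_n\,n\lambda^{n-1}d\lambda\,d\theta$. If $x\in X_\epsilon$, then for this particular $\theta$
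$$\log\lambda+h_B(\theta)=\theta\cdot x\le(1-\epsilon)h_B(\theta)+\epsilon h_A(\theta),$$
that is, $\lambda\le e^{\epsilon(h_A-h_B)(\theta)}$. Consequently
$$e^{-n\epsilon\kappa(A)}\le\frac{\mu(X_\epsilon)}{\omega_n}\le\int_\Delta e^{n\epsilon(h_A-h_B)}d\theta.$$
The two outer terms equal $1$ at $\epsilon=0$. Comparing their derivatives there proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop lower}]
Order the monomials of degree at most $k\Lambda$ by $\prec$ and apply the Gram-Schmidt process, without normalization, in $L^2(B,e^{-kw}dV)$. This produces orthogonal $\alpha$-monic polynomials $P_{k,\alpha}$. The change of basis has determinant $1$, and the monomials are orthogonal in $L^2(B,dV)$. Hence
$$L_{k\Lambda}(kw)=\sum_{\abs\alpha\le k\Lambda}\Psi_k(\alpha),\qquad\Psi_k(\alpha)=\log\frac{\int_B\abs{P_{k,\alpha}}^2e^{-kw}dV}{\int_B\abs{z^\alpha}^2dV}.$$
Let $\tau\ge0$ be such that $K_\tau=\ens{w\le-\tau}$ has positive measure. Since $e^{-kw}\ge e^{k\tau}\one_{K_\tau}$, Lemma \ref{lem sym} gives
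\begin{equation}\label{Psi k}
\Psi_k(\alpha)\ge k\tau+\log\int_{K_\tau^\sharp}\abs{z^\alpha}^2dV-\log\int_B\abs{z^\alpha}^2dV.
\end{equation}
For $\tau=0$ the set $K_\tau^\sharp$ has full measure in $B$, so $\Psi_k\ge0$.

For $\xi\in(0,\infty)^n$ with $\abs\xi<\Lambda$, let $\lfloor k\xi\rfloor$ be the multi-index formed by the integer parts of the $k\xi_j$, and let
$$\Psi(\xi)=\liminf_{k\to\infty}\frac1k\Psi_k(\lfloor k\xi\rfloor).$$
Each multi-index equals $\lfloor k\xi\rfloor$ on a set of measure at most $k^{-n}$. As $\Psi_k\ge0$, Fatou's lemma and \eqref{polar} yield
\begin{equation}\label{Fatou}
\liminf_{k\to\infty}\frac{n!}{k^{n+1}}L_{k\Lambda}(kw)\ge n!\int_{\abs\xi<\Lambda}\Psi\,d\xi=\int_0^\Lambda\left(\int_\Delta\Psi(\lambda\theta)\,d\theta\right)n\lambda^{n-1}d\lambda.
\end{equation}

For $\alpha=\lfloor k\xi\rfloor$ and $z\in B$ we have
$$\Big(\prod_{j=1}^n\abs{z_j}^{2\xi_j}\Big)^k\le\abs{z^\alpha}^2\le e^{kh_B(\alpha/k)}.$$
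We insert these bounds in \eqref{Psi k}, divide by $k$ and let $k\to\infty$. The $L^k(K_\tau^\sharp)$ norm of a bounded function tends to its essential supremum, and $\alpha/k\to\xi$. Hence
$$\Psi(\xi)\ge\tau+h_{K_\tau^\sharp}(\xi)-h_B(\xi).$$
By homogeneity, Lemma \ref{lem toric} and $\abs{K_\tau^\sharp}=\abs{K_\tau}$, it follows that
$$\int_\Delta\Psi(\lambda\theta)\,d\theta\ge\tau-\lambda\kappa(K_\tau),\quad0<\lambda<\Lambda.$$
The supremum of the right-hand side over $\tau$ is $\psi_w(\lambda)$, and \eqref{Fatou} concludes the proof.
\end{proof}

\subsection{The upper bound}

The argument below is the one behind the local holomorphic Morse inequalities of \cite{Ber04}. We give it in full, as our weights are not smooth.

\begin{proof}[Proof of Proposition \ref{prop upper}]
The space of polynomials of degree at most $k\Lambda$ has dimension $d_k\le(\Lambda+1)^nk^n$. For $s\ge0$, let $(e_j)$ be an orthonormal basis of this space in $L^2(B,e^{-sw}dV)$, and let $\beta_s=\sum_j\abs{e_j}^2e^{-sw}$. Then
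\begin{equation}\label{Bergman}
\int_B\beta_s\,dV=d_k,\qquad\beta_s(a)=\max_{P\ne0}\frac{\abs{P(a)}^2e^{-sw(a)}}{\int_B\abs P^2e^{-sw}dV},
\end{equation}
where $P$ runs over the same space. By Jacobi's formula for the derivative of a determinant, $\frac d{ds}L_{k\Lambda}(sw)=\int_B(-w)\beta_s\,dV$. Thus
\begin{equation}\label{Jacobi}
L_{k\Lambda}(kw)=\int_0^k\int_B(-w)\beta_s\,dV\,ds.
\end{equation}

Fix $\epsilon>0$. The set $K=\ens{w\le-\epsilon}$ is a compact subset of $\ens{w<0}$. By Taylor's formula there is $\delta>0$ such that, for $a\in K$ and $\norm\zeta<\delta$, we have $a+\zeta\in B$ and
$$w(a+\zeta)\le w(a)+2\,\mathrm{Re}\,Q_a(\zeta)+H_a(\zeta),\qquad H_a(\zeta)=\sum_{i,j=1}^nw_{i\bar j}(a)\zeta_i\bar\zeta_j+\epsilon\norm\zeta^2,$$
where $Q_a$ is a holomorphic polynomial with $Q_a(0)=0$. The set $\ens{H_a<\epsilon\delta^2}$ lies in $B_\delta$, and $H_a$ is invariant under the rotations $\zeta\mapsto e^{it}\zeta$. We apply the submean inequality to $|P(a+\zeta)e^{-sQ_a(\zeta)}|^2$ on the orbits of these rotations. For $s>0$ this gives
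\begin{align*}
\int_B\abs P^2e^{-sw}dV&\ge\abs{P(a)}^2e^{-sw(a)}\int_{\ens{H_a<\epsilon\delta^2}}e^{-sH_a}dV\\
&=\frac{\abs{P(a)}^2e^{-sw(a)}}{s^n\det(D^2w(a)+\epsilon\,\Id)}\int_{\{\norm\zeta^2<s\epsilon\delta^2\}}e^{-\norm\zeta^2}dV.
\end{align*}
The last integral tends to $\pi^n$ as $s\to\infty$. By \eqref{Bergman} there is therefore $s_0$, independent of $k$, such that
$$\beta_s\le(1+\epsilon)\frac{s^n}{\pi^n}\det(D^2w+\epsilon\,\Id)\quad\text{on }K,\text{ for }s\ge s_0.$$
We use this in \eqref{Jacobi}. For $s<s_0$, and outside $K$, we use only the first identity in \eqref{Bergman}. We obtain
$$L_{k\Lambda}(kw)\le s_0d_k\sup_B(-w)+\epsilon kd_k+\frac{(1+\epsilon)k^{n+1}}{(n+1)\pi^n}\int_K(-w)\det(D^2w+\epsilon\,\Id)\,dV.$$
Multiply by $n!/k^{n+1}$, let $k\to\infty$ and then $\epsilon\to0$. Since $n!/\pi^n=1/\omega_n$, the proposition follows.
\end{proof}

\section{Comparison theorem for $\PSH$ functions}\label{sect psh}

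We now prove the comparison for plurisubharmonic functions in the ball. No Sobolev regularity is required here.

\begin{theorem}\label{thm psh}
Let $f\in L^1(B)$ with $f\ge0$, and let $\rho\in\Pz$ satisfy $\MA(\rho)\le\omega_n^{-1}f\,dV$. If $s>0$ and the set $K=\ens{\rho\le-s}$ has positive measure, then
$$s\le\W_1[f](\abs K).$$
\end{theorem}

We fix $f$, $\rho$, $s$ and $K$ as in the statement. The set $K$ is compact in $B$, so $T=\kappa(K)$ is positive and finite. Consider the nonincreasing function
$$\phi(t)=\left(\frac1{\omega_n}\int_0^{\omega_ne^{-nt}}f^*\right)^{\frac1n},\quad t\ge0.$$
By \eqref{HL}, every Borel set $A\subset B$ of positive measure satisfies
\begin{equation}\label{mass phi}
\MA(\rho)(A)\le\phi(\kappa(A))^n.
\end{equation}
Let $\ell(\lambda)$ be the length of the interval $\ens{t\in[0,T]\mid\phi(t)>\lambda}$, and set
$$\Phi(y)=(n+1)\int_0^y\lambda^n\ell(\lambda)\,d\lambda,\quad y\ge0.$$
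The change of variable $b=\omega_ne^{-nt}$ in \eqref{def W} gives
\begin{equation}\label{W ell}
\W_1[f](\abs K)=\int_0^T\phi(t)\,dt=\int_0^\infty\ell(\lambda)\,d\lambda.
\end{equation}

The first lemma provides a family of functions whose energy decreases at a rate controlled by their mass.

\begin{lemma}\label{lem env}
There are functions $v_c\in\Pz$, $0<c<s$, with the following properties, where $m(c)=\left(\MA(v_c)(B)\right)^{1/n}$:
\begin{enumerate}[(i)]
\item\label{env 1} $v_c\ge c-s$ in $B$, with equality on $K$;
\item\label{env 2} $\MA(v_c)(A)\le\MA(\rho)(A)$ for every Borel set $A$ with $K\subset A\subset B$;
\item\label{env 3} $\En(v_c)-\En(v_{c'})\ge(n+1)(c'-c)\,m(c')^n$ for $0<c<c'<s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=\max(\rho,-s)$ and
$$v_c=\Env\big(\min(w+c,0)\big).$$
By \ref{P env}, $v_c\in\PSH(B)\cap C^0(\clos B)$ and $v_c=0$ on $\partial B$. The constant $c-s$ lies below the obstacle $\min(w+c,0)$ and coincides with it on $K$. This proves \ref{env 1}.

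In particular $v_c\not\equiv0$, so $v_c<0$ in $B$ by the maximum principle. By \ref{P env}, $\MA(v_c)$ is then carried by $\ens{v_c=w+c}$. Since $v_c\le w+c$, \ref{P mass} gives $\MA(v_c)\le\MA(w)$. The measures $\MA(w)$ and $\MA(\rho)$ agree on the open set $B\setminus K$, and they have the same finite total mass by \ref{P mass}. Hence they agree on every Borel set containing $K$. This proves \ref{env 2} and shows that $v_c\in\Pz$.

Finally, \ref{P holder} and Young's inequality give
$$(n+1)\int_B(-v_c)\,\MA(v_{c'})\le\En(v_c)+n\,\En(v_{c'}).$$
Subtracting $(n+1)\En(v_{c'})$ from both sides, we get
$$(n+1)\int_B(v_{c'}-v_c)\,\MA(v_{c'})\le\En(v_c)-\En(v_{c'}).$$
On the set $\ens{v_{c'}=w+c'}$, which carries $\MA(v_{c'})$, we have $v_{c'}-v_c\ge c'-c$. This proves \ref{env 3}.
\end{proof}

The second lemma bounds the energy in terms of the mass. This is where symmetrization is used.

\begin{lemma}\label{lem mass}
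For $0<c<s$ we have $0<\En(v_c)\le\Phi(m(c))$.
\end{lemma}

\begin{proof}
Write $v=v_c$ and $m=m(c)$. By Lemma \ref{lem env} \ref{env 1}, $\psi_v(\lambda)\ge s-c-\lambda T$, which is positive for small $\lambda$. Theorem \ref{thm energy} thus shows that $\En(v)>0$.

For $0<\tau<s-c$, the set $A_\tau=\ens{v\le-\tau}$ contains $K$, so $\kappa(A_\tau)\le T$. By Lemma \ref{lem env} \ref{env 1}, \ref{env 2} and \eqref{mass phi},
\begin{align*}
\En(v)=\int_0^{s-c}\MA(v)(A_\tau)\,d\tau&\le\int_0^{s-c}\min\big(m,\phi(\kappa(A_\tau))\big)^nd\tau\\
&=\int_0^m\big|\ens{\tau\in(0,s-c)\mid\phi(\kappa(A_\tau))>\lambda}\big|\,n\lambda^{n-1}d\lambda.
\end{align*}
If $\phi(\kappa(A_\tau))>\lambda$, then $\kappa(A_\tau)\le\ell(\lambda)$, because $\phi$ is nonincreasing and $\kappa(A_\tau)\le T$. By \eqref{def psi}, such a $\tau$ satisfies
$$\tau\le\psi_v(\lambda)+\lambda\kappa(A_\tau)\le\psi_v(\lambda)+\lambda\ell(\lambda).$$
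Using Theorem \ref{thm energy}, we deduce that
$$\En(v)\le\int_0^m\big(\psi_v(\lambda)+\lambda\ell(\lambda)\big)\,n\lambda^{n-1}d\lambda\le\frac1{n+1}\En(v)+\frac n{n+1}\Phi(m).$$
As $\En(v)$ is finite, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm psh}]
The function $\Phi$ is continuous and nondecreasing, and $\Phi(0)=0$. By Lemma \ref{lem mass}, the equation $\Phi(y)=\En(v_c)$ has a smallest solution $y(c)$, and $0<y(c)\le m(c)$. By Lemma \ref{lem env} \ref{env 3}, the function $y$ is nonincreasing on $(0,s)$. So is
$$J(c)=\int_0^{y(c)}\ell(\lambda)\,d\lambda.$$
For $c<c'$, the same property gives
$$(c'-c)\,y(c')^n\le\frac{\Phi(y(c))-\Phi(y(c'))}{n+1}=\int_{y(c')}^{y(c)}\lambda^n\ell(\lambda)\,d\lambda\le y(c)^n\big(J(c)-J(c')\big).$$
At almost every $c$, $y$ is continuous and $J$ is differentiable. Letting $c'$ decrease to such a point $c$, we find $J'(c)\le-1$. Since $J$ is nonnegative and nonincreasing,
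$$s\le\int_0^s(-J'(c))\,dc\le\sup_{0<c<s}J(c)\le\int_0^\infty\ell(\lambda)\,d\lambda.$$
By \eqref{W ell}, this is the desired inequality.
\end{proof}

\section{Proof of the main result}\label{sect proof}

As in \cite{RT77,ADO20}, we mollify $u$ and compare it with solutions of auxiliary Monge-Amp\`ere equations. In \cite{ADO20} these solutions have to converge uniformly, which leads to the condition $r>n$. We do not need them to converge. We use instead that, for $a>0$, the quantity $\W_1[f](a)$ is stable under $L^1$ perturbations of $f$.

\begin{proof}[Proof of Theorem \ref{main thm}]
For $A\in\Herm^n$, let $\det_+A$ be the product of the positive parts of the eigenvalues of $A$. It equals $\det A$ on $\coneb_n$ and $0$ elsewhere. It is continuous and bounded by the $n$-th power of the operator norm. Let
$$f=\one_{\ens{u<0}}\,{\det}_+(D^2u)\ \text{ in }\Om,\qquad f=0\ \text{ outside }\Om.$$
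By \eqref{problem} and \eqref{comparison}, $f\le g_+^n$ a.e. It suffices to prove that
\begin{equation}\label{goal}
s\le\W_R[f](a_s)\quad\text{whenever }s>0\text{ and }a_s:=\abs{\ens{u<-s}}>0.
\end{equation}
Indeed, if $0<s<(u_-)^*(a)$, then $a_s>a$, and \eqref{goal} gives $s\le\W_R[g_+^n](a)$. This is \eqref{talenti}, and \eqref{sup estim} is the case $a=0$.

Let $z_0$ be the center of a ball of radius $R$ containing $\Om$. Replacing $u$ by $R^{-2}u(z_0+Rz)$ replaces $f$ by $\tilde f(z)=f(z_0+Rz)$, and $\W_1[\tilde f](a)=R^{-2}\W_R[f](R^{2n}a)$. In proving \eqref{goal} we may therefore assume that $R=1$ and $\Om\subset B$.

Fix $0<\eta<s/3$ and let $V=\ens{u<-\eta}$. Since $u\ge0$ on $\partial\Om$, the closure of $V$ is a compact subset of the open set $\ens{u<0}\subset\Om$, and $u=-\eta$ on $\partial V$. Choose a continuous function $0\le\chi\le1$, with compact support in $\ens{u<0}$, such that $\chi=1$ on $V$. By mollification we find smooth functions $u_j$ converging to $u$, uniformly and in $W^{2,n}$, on a neighborhood of the support of $\chi$. The continuity and the growth of $\det_+$ imply that $\chi\det_+(D^2u_j)\to\chi f$ in $L^1(B)$. These functions are continuous on $\clos B$, so we can pick $f_j\in C^\infty(\clos B)$ with
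$$\chi\,{\det}_+(D^2u_j)<f_j\le\chi\,{\det}_+(D^2u_j)+\frac1j\quad\text{on }\clos B.$$
Then $\epsilon_j=\norm{f_j-\chi f}_{L^1(B)}\to0$. Let $\rho_j\in\Pz$ be the smooth solution of $\det D^2\rho_j=f_j$ given by \ref{P CKNS}.

The function $\rho_j-u_j$ has no local maximum in $V$. At such a point we would have $D^2u_j\ge D^2\rho_j>0$, hence $\det_+(D^2u_j)\ge f_j$, contrary to the choice of $f_j$. Take $j$ so large that $\abs{u_j-u}\le\eta$ on $\clos V$. On $\partial V$ we have $\rho_j-u_j\le2\eta$, so this inequality holds in $V$ as well. Thus
$$\rho_j\le u+3\eta\quad\text{in }V.$$
In particular, $\ens{\rho_j\le-(s-3\eta)}$ contains $\ens{u<-s}$ and has measure at least $a_s$. By Theorem \ref{thm psh} and \eqref{HL},
$$s-3\eta\le\W_1[f_j](a_s)\le\frac1n\int_{a_s}^{\omega_n}\left(\frac{\epsilon_j}{\omega_n}+\frac1{\omega_n}\int_0^bf^*\right)^{\frac1n}\frac{db}b.$$
Since $a_s>0$, the right-hand side tends to $\W_1[f](a_s)$ as $j\to\infty$. Letting $\eta\to0$, we obtain \eqref{goal}.
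\end{proof}

\begin{proof}[Proof of Corollary \ref{main cor}]
\ref{cor Lp} With $\varphi(b)=(g_+)^*(\abs{B_R}b)$ we have
$$\W_R[f](0)=\frac{R^2}n\int_0^1\left(\int_0^b\varphi^n\right)^{\frac1n}\frac{db}b,\qquad\int_0^1\varphi^p=\frac1{\abs{B_R}}\int_\Om g_+^p\,dV.$$
This gives the estimate. The constant is optimal by Example \ref{ex radial}, applied to the radial data with profiles $\min(\varphi,k)+1/k$, $k\to\infty$. If $\norm\varphi_{L^p(0,1)}=1$, H\"older's inequality gives $\int_0^b\varphi^n\le b^{1-n/p}$, whence $C_{n,p}\le p/(p-n)$. The choice $\varphi=e^{nt/p}\one_{(0,e^{-nt})}$ gives $C_{n,p}\ge(1+t)e^{-t(p-n)/p}$, and we take $t=n/(p-n)$.

\ref{cor Orlicz} Let $\nu(t)=\abs{B_R}^{-1}\int_{\ens{f>e^t}}f\,dV$. By \eqref{HL}, $\int_0^bf^*\le be^t+\abs{B_R}\nu(t)$ for all $b,t\ge0$. The change of variable $b=\abs{B_R}e^{-nt}$ then yields
$$\frac{\W_R[f](0)}{R^2}\le\int_0^\infty\left(e^{-(n-1)t}+\nu(t)\right)^{\frac1n}dt\le\frac n{n-1}+\int_0^\infty\nu(t)^{\frac1n}dt.$$
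By H\"older's inequality the last integral is at most $I^{\frac{n-1}n}\left(\int_0^\infty\Theta'\nu\,dt\right)^{\frac1n}$. By Fubini's theorem, $\int_0^\infty\Theta'\nu\,dt\le\abs{B_R}^{-1}\int_\Om f\,\Theta(\log_+f)\,dV$.

\ref{cor Ln} If $0<a<\abs{\ens{u<-s}}$, then
$$s\le(u_-)^*(a)\le\W_R[f](a)\le\frac{\norm{g_+}_{L^n(\Om)}}{n\,\omega_n^{1/n}}\log\frac{\abs{B_R}}a.$$
We conclude by letting $a$ increase to $\abs{\ens{u<-s}}$.
\end{proof}

\end{document}
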